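\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Stability of the KP-II line soliton in $L^2(\R^2)$]
{Stability of the line soliton of the KP-II equation under arbitrary square integrable perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the line soliton of the KP-II equation on $\R^2$ is orbitally and asymptotically stable, up to a bending of its crest, under perturbations in $L^2(\R^2)$ of any size.
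\end{abstract}
\maketitle

\section{Introduction}

This paper describes the long time behavior of those solutions of the Kadomtsev--Petviashvili II equation \cite{KP}
\begin{equation}\label{KP}
\pd_x(\pd_tu+\pd_x^3u+3\pd_x(u^2))+3\pd_y^2u=0,\qquad (x,y)\in\R^2,
\end{equation}
which differ from a line soliton by a square integrable function. The line solitons are $\varphi_c(x-2ct)$, where
$$\varphi_c(x)=c\sech^2\big(\sqrt{c/2}\,x\big),\qquad c>0 .$$
All functions are real valued, and $\|\cdot\|$ is the $L^2$ norm in the spatial variables.

We use the following facts on the Cauchy problem. By Bourgain \cite{B}, equation \eqref{KP} has a global flow on $L^2(\R^2)$ which conserves the norm. Molinet, Saut and Tzvetkov \cite[Theorem 1.2]{MST} construct, by a fixed point argument, a global solution with $u-\varphi_c(x-2ct)\in C(\R;L^2(\R^2))$ for every $u_0\in\varphi_c+L^2(\R^2)$. Their Theorem 1.1 gives a global flow on $L^2$ of the cylinder. In each case the solution depends continuously on the data in $L^2$, uniformly on bounded time intervals, and $H^\infty=\bigcap_sH^s$ regularity is propagated. Unless stated otherwise, solutions of \eqref{KP} are given by these flows.

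Here is our main result.

\begin{theorem}\label{thm1}
Let $c>0$ and let $u$ be the solution of \eqref{KP} with data $u_0\in\varphi_c+L^2(\R^2)$. There is a continuous function $\gamma(t,y)$, with $\gamma(t,\cdot)-2ct\in H^1(\R)$, such that
\begin{equation}\label{orb}
\|u(t)-\varphi_c(x-\gamma(t,y))\|^2+\sqrt{2c}\,\|\gamma_y(t)\|^2\le 9\,\|u_0-\varphi_c\|^2,\qquad\forall\,t\in\R .
\end{equation}
There are solutions $g_\pm\in C(\R;L^2(\R^2))$ of \eqref{KP}, with $\|g_\pm\|\le\|u_0-\varphi_c\|$, such that as $t\to\pm\infty$,
\begin{gather}
\|u(t)-\varphi_c(x-\gamma(t,y))-g_\pm(t)\|\to0,\label{res}\\
\|\gamma_y(t)\|\to0,\qquad \sup_y|\gamma(t,y)-2ct|=o(|t|^{1/2}).\label{crest}
\end{gather}
Moreover, for every $\eps>0$,
\begin{equation}\label{asy}
\lim_{t\to+\infty}\|u(t)-\varphi_c(x-\gamma(t,y))\|_{L^2(x>\eps t)}=0 .
\end{equation}
\end{theorem}

Thus no perturbation of finite $L^2$ norm, however large, changes the final amplitude of the line soliton or leaves a second wave travelling to the right. The proof needs a large data result on the zero background.

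\begin{theorem}\label{thm2}
Every solution $f\in C(\R;L^2(\R^2))$ of \eqref{KP} satisfies $\|f(t)\|_{L^2(x>\eps t)}\to0$ as $t\to+\infty$, for every $\eps>0$.
\end{theorem}

Mizumachi and Tzvetkov \cite{MT} proved orbital and asymptotic stability of the line soliton under small perturbations in $L^2(\R\times\T)$, and asked for an extension to perturbations in $H^s(\R^2)$. Theorem \ref{thm1} gives this extension for all $s\ge0$. It also implies their orbital stability statement, in a form which is uniform in the period.

\begin{corollary}\label{cor}
Let $L>0$ and let $u$ be the solution of \eqref{KP} with data $u_0\in L^2(\R\times\R/L\Z)$. For every $t\in\R$,
$$\inf_{\gamma\in H^1(0,L)}\Big(\|u(t)-\varphi_c(x-\gamma(y))\|^2_{L^2(\R\times(0,L))}+\sqrt{2c}\,\|\gamma_y\|_{L^2(0,L)}^2\Big)\le9\|u_0-\varphi_c\|^2_{L^2(\R\times(0,L))}.$$
\end{corollary}

For fixed $L$, Poincar\'e's inequality allows one to replace $\gamma$ by a constant, at the cost of a factor depending on $c$ and $L$.

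The earlier stability results on the plane require small perturbations with extra structure. Villarroel and Ablowitz \cite{VA} treat weighted data by inverse scattering. Mizumachi proved modulational stability for exponentially localized perturbations in \cite{M1}, where he also showed that the shift must be allowed to depend on $y$. In \cite{M2} he treated perturbations which are small in a polynomially weighted $H^1$ space, or which lie in $\pd_xL^2$ and are small in a norm stronger than $L^2$. The convergence obtained there holds to the right of the crest and at bounded distance behind it. For localized data, \cite{M1,M3} give decay rates and a description of the phase shift, which Theorem \ref{thm1} does not provide. Pompili \cite{P} reached $L^2$ regularity through the B\"acklund transform. His theorem gives orbital stability for small perturbations on a manifold of codimension one in $|D_x|^{1/2}L^2\cap L^2\cap\langle y\rangle^{0-}L^1$.

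As for Theorem \ref{thm2}, the small data case follows from the virial identity of de Bouard and Martel \cite{dBM}. For large data, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP} obtained decay along sequences of times and in certain exterior regions. Chen \cite{C} recently proved scattering for large data which satisfy a scale invariant localization condition.

Let us describe the proof. As in Merle and Vega \cite{MV}, Buckmaster and Koch \cite{BK} and \cite{MT}, we remove the soliton with the Miura transform. As in Kenig and Martel \cite{KM} and \cite{P}, we read the Miura relation as a forced viscous Burgers equation in which $y$ is the time. Its unknown $v$ is a perturbed kink. If $u$ is given, the equation is parabolic for decreasing $y$ and the kink is expansive. It can then be solved for every $u\in\varphi_c+L^2$, provided that we do not ask the perturbation of the kink to lie in $L^2(\R^2)$. This yields a solution $f$ of \eqref{KP} with $\|f\|\le\|u_0-\varphi_c\|$. If instead $f$ is regarded as given, $v$ solves a Burgers equation for increasing $y$ and the kink is a viscous shock. The contraction up to a shift of Kang and Vasseur \cite{KV} holds for perturbations of any size, and it leads to \eqref{orb}. For small data, two-sided estimates of this kind were obtained in \cite{P}.

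For Theorem \ref{thm2}, the cubic term in the virial identity of \eqref{KP} is no longer small. We use the virial identity of the modified equation, which has a sign, with a weight built from the solution. To obtain \eqref{res} we must also exclude a transfer of mass to very long waves on the crest. For this we apply a second Darboux transformation and show that the density of these waves is essentially transported.

The radiation $g_\pm$ solves the nonlinear equation. By \cite[Theorem 1.1]{C} it can be replaced in \eqref{res} by a linear wave if, for instance, $g_\pm(0)\in L^{3/2}(\R^2)$. We do not characterize the data $u_0$ for which such a replacement is possible. Note that general $L^2$ solutions of \eqref{KP} do not scatter \cite[Theorem 1.3]{C}. We do not claim that the constant $9$ is optimal.

\section{The mKP-II equation}

Equation \eqref{KP} is invariant under $u\mapsto\kappa^2u(\kappa^3t,\kappa x,\kappa^2y)$, so we take $c=2$ and write
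$$Q=\tanh,\qquad\varphi=\varphi_2=2Q',\qquad Q^\gamma=Q(x-\gamma(y)),\qquad\varphi^\gamma=2Q^\gamma_x .$$
We denote by $\|\cdot\|_x$ the $L^2$ norm in $x$ at fixed $y$. Unless indicated otherwise, $\int$ is taken in $x$ and $\iint$ in $(x,y)$. We fix an even $\beta\in C_c^\infty(-2,2)$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$.

To avoid antiderivatives, we write the modified KP-II equation as a system:
\begin{gather}
v_y=(q+v^2)_x,\label{m1}\\
v_t+N=0,\qquad N=(v_{xx}+4v^3+6vq)_x+3q_y.\label{m2}
\end{gather}
The two Miura transforms are $u=q+v_x$ and $f=q-v_x$. The kink $v=Q(x-4t)$, $q=Q'(x-4t)$ is a solution, with $u=\varphi(x-4t)$ and $f=0$. We call a solution \emph{regular} if $v\in C^1(\R;C^\infty(\R^2))$ and $q\in C(\R;C^\infty(\R^2))$. The following identities are classical; compare \cite{KM}.

\begin{lemma}\label{alg}
If $v,q$ are smooth in $(x,y)$ and satisfy \eqref{m1}, then $U=q\pm v_x$ satisfies
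\begin{gather}
N=(4v_{xx}\mp12vv_x+4v^3+6Uv\mp3U_x)_x+3U_y,\label{NU}\\
N_y\pm N_{xx}-2(vN)_x=(U_{xxx}+6UU_x)_x+3U_{yy}.\label{LN}
\end{gather}
For a regular solution of \eqref{m1}--\eqref{m2}, both $q\pm v_x$ solve \eqref{KP} in distributions. Moreover, for $k\in\R$ and $z=v-k$,
\begin{equation}\label{law}
(z^2)_t+\big[(z^2)_{xx}-3z_x^2-3(q+2kz)^2-8kz^3\big]_x+\big[6zq+12kz^2+4z^3\big]_y=0 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{NU}, substitute $q=U\mp v_x$ and eliminate $v_{xy}$ by \eqref{m1}. With $A=v_{xx}+4v^3+6vq$, equation \eqref{m1} gives
$$A_y-2vN=q_{xxx}+6qq_x+6v_xv_{xx},\qquad N_x-3v_{yy}=v_{xxxx}+6(qv_x)_x .$$
The left side of \eqref{LN} equals $3U_{yy}+\pd_x[(A_y-2vN)\pm(N_x-3v_{yy})]$, which proves \eqref{LN}. Differentiating \eqref{m1} in $t$ gives $U_{xt}=v_{ty}\pm v_{txx}-2(vv_t)_x$, so that \eqref{m2} and \eqref{LN} imply \eqref{KP}. To get \eqref{law}, multiply \eqref{m2} by $2z$ and use, with $P=v^2-k^2$,
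\begin{gather*}
12z(vq)_x+6zq_y=(12zvq-3q^2)_x+6(zq)_y-12qP_x,\\
qP_x=(qP+\tfrac12P^2)_x-(\tfrac13z^3+kz^2)_y.\qedhere
\end{gather*}
\end{proof}

Next is the energy identity for \eqref{m1} alone.

\begin{lemma}\label{yen}
Let $\gamma\in H^1_{loc}(\R)$, and let $v=Q^\gamma+Z$, $q=Q^\gamma_x+p$ satisfy \eqref{m1}, with $Z\in L^\infty_{loc}(\R_y;L^2_x)$ and $Z_x,p\in L^2_{loc}(\R_y;L^2_x)$. Then $Z\in C(\R_y;L^2_x)$, and for every bounded Lipschitz function $\phi(x)$,
\begin{equation}\label{star}
\frac12\frac d{dy}\int\phi Z^2+\int\phi\,pZ_x=\int\phi\,Q^\gamma_x(Z^2+\gamma_yZ)-\int\phi'\Big(pZ+Q^\gamma Z^2+\frac23Z^3\Big).
\end{equation}
The same is true with $Q^\gamma$ replaced by the constant $-1$.
\end{lemma}

\begin{proof}
Since $Q'+Q^2=1$, equation \eqref{m1} reads $Z_y=\gamma_yQ_x^\gamma+(p+2Q^\gamma Z+Z^2)_x$. The right side is in $L^2_{loc}(\R_y;H^{-1})$, so $Z$ is continuous and we may test with $\phi Z$.
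\end{proof}

Finally, we record a comparison estimate.

\begin{lemma}\label{ws}
On $[0,T]\times\R^2$, let $e,e_x,b,b_x$ be bounded, let $e,(be)_x,R\in L^\infty_tL^2$, and suppose that in distributions
$$\pd_x\big(e_t+e_{xxx}+6(be)_x+3(e^2)_x-R\big)+3e_{yy}=0 .$$
Then $e\in C([0,T];L^2)$ and $\|e(t)\|\le\exp(3T\|b_x\|_{L^\infty})\big(\|e(0)\|+\|R\|_{L^1_tL^2}\big)$.

Consequently, let $f\in L^\infty_{loc}(\R;L^2)$ be a continuous distributional solution of \eqref{KP}, with $f,f_x$ bounded on bounded time intervals. Then $f$ is Bourgain's solution with data $f(0)$.
\end{lemma}

\begin{proof}
After a Fourier transform we may divide by the frequency $\xi$ dual to $x$, outside the null set $\{\xi=0\}$. So $e$ satisfies Duhamel's formula for the unitary linear group, with a source in $L^\infty_tL^2$. Hence $\frac d{dt}\|e\|^2=-6\iint b_xe^2+2\iint Re$, and the estimate follows. For the last statement, take $b=f$ and $e=f_n-f$, where $f_n$ are solutions with data in $H^\infty$ which converge to $f(0)$ in $L^2$.
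\end{proof}

\section{The Miura transform on $\varphi+L^2(\R^2)$}

In this section we invert $v\mapsto u$ on the whole affine space $\varphi+L^2(\R^2)$. If $u=\varphi+w$, $v=Q+z$ and $q=u-v_x$, then \eqref{m1} becomes
\begin{equation}\label{burg}
z_y=(w-z_x+2Qz+z^2)_x .
\end{equation}
We solve it in the space
$$\cX=\{z\in C_0(\R_y;L^2_x):z_x\in L^2(\R^2)\},\qquad\|z\|_\cX^2=\sup_y\|z\|_x^2+\|z_x\|^2,$$
where $C_0$ means continuous and tending to zero at $\pm\infty$. From $\|z\|_{L^\infty_x}^2\le\|z\|_x\|z_x\|_x$ we get
$$\|z\|_{L^4_yL^\infty_x}+\|z\|_{L^6(\R^2)}\le C\|z\|_\cX .$$
A subscript $\omega$ indicates that an $L^2$ norm is taken with the weight $\omega=\sech x$. We put $\|e\|_\cY=\sup_y\|e\|_{x,\omega}+\|e\|_\omega+\|e_x\|_\omega$.

\begin{proposition}\label{inv}
For every $w\in L^2(\R^2)$, equation \eqref{burg} has a unique solution $z\in\cX$. Put $V(w)=Q+z$ and $F(w)=w-2z_x$. Then
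\begin{equation}\label{mass}
\|z\|_\cX^2\le2\|w\|^2,\qquad\|F(w)\|^2=\|w\|^2-2\iint\varphi z^2 ,
\end{equation}
and for all $a>0$, $\tilde w\in C_c^\infty(\R^2)$ and $y\in\R$,
\begin{equation}\label{huber}
\|z(y)\|_x^2\le2a\|\tilde w_x\|_{L^1(\R^2)}+\tfrac12\|w-\tilde w\|^2+a^{-4}\int z^6(x,y)\,dx .
\end{equation}
The maps $w\mapsto z\in\cY$ and $w\mapsto F(w)\in L^2$ are continuous on $L^2$. If $w\in H^\infty$, then $z$ is smooth, and each of its derivatives is bounded in terms of a Sobolev norm of $w$.
\end{proposition}

Uniqueness rests on a spectral gap in the weighted space.

\begin{lemma}\label{gap}
Let $b\in\cX$. Suppose that $\|e\|_{x,\omega}\in L^\infty(\R_y)$, $\|e_x\|_{x,\omega}\in L^2_{loc}(\R_y)$, and
$$e_y+e_{xx}-2((Q+b)e)_x=G_x+H .$$
Then $\|e\|_\cY\le C(\|G\|_\omega+\|H\|_\omega)$, where $C$ depends only on a bound for $\|b\|_\cX$.
\end{lemma}

\begin{proof}
Test with $\omega e$. Since $\omega Q'-\omega'Q=\omega$, $|\omega'|\le\omega$ and $\omega''\le\omega$, we find
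$$\tfrac12\tfrac d{dy}\|e\|_{x,\omega}^2\ge\|e_x\|_{x,\omega}^2+\tfrac12\|e\|_{x,\omega}^2-\big(\|e\|_{x,\omega}+\|e_x\|_{x,\omega}\big)\big(2\|b\|_{L^\infty_x}\|e\|_{x,\omega}+\|G\|_{x,\omega}+\|H\|_{x,\omega}\big).$$
By Young's inequality,
$$-\tfrac d{dy}\|e\|_{x,\omega}^2+\tfrac12\big(\|e\|_{x,\omega}^2+\|e_x\|_{x,\omega}^2\big)\le C\|b\|_{L^\infty_x}^4\|e\|_{x,\omega}^2+C\big(\|G\|_{x,\omega}^2+\|H\|_{x,\omega}^2\big).$$
The coefficient $\|b\|^4_{L^\infty_x}$ is integrable. Apply Gronwall's lemma on $[y,n]$. The value at $n$ contributes $O(\exp((y-n)/2))$, which disappears as $n\to\infty$. This bounds $\sup_y\|e\|_{x,\omega}$, and an integration in $y$ bounds the other two terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inv}]
By \eqref{star} with $\gamma=0$, $\phi=1$ and $p=w-z_x$, solutions of \eqref{burg} satisfy
\begin{equation}\label{en0}
\frac12\frac d{dy}\|z\|_x^2=\|z_x\|_x^2+\int Q'z^2-\int wz_x .
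\end{equation}
If $\|z\|_x$ vanishes at the right endpoint of the interval of existence, it follows that
\begin{equation}\label{en1}
\|z(y)\|_x^2+\int_{y'>y}\|z_x\|_x^2\,dy'\le\int_{y'>y}\|w\|_x^2\,dy' .
\end{equation}
For decreasing $y$, equation \eqref{burg} is locally well-posed in $C_yL^2_x\cap L^2_yH^1_x$ by the usual contraction argument. By \eqref{en1} there is a solution on $y\le n$ with $z(n)=0$. By the Aubin--Lions lemma, a subsequence converges in $L^2_{loc}(\R^2)$ as $n\to\infty$. The limit solves \eqref{burg} on $\R^2$ and satisfies \eqref{en1}. By Lemma \ref{yen} it is continuous in $y$ and satisfies \eqref{en0}.

Let $z_a=\max(-a,\min(z,a))$, and let $\eta$ be the primitive of this truncation with $\eta(0)=0$. Testing \eqref{burg} with $z_a$ gives
$$\frac d{dy}\int\eta(z)=\|\pd_xz_a\|_x^2+\int Q'z_a^2-\int w\,\pd_xz_a\ge-\frac14\|w-\tilde w\|_x^2-a\int|\tilde w_x| .$$
Integrate from $y$ to $+\infty$ and use $z^2\le2\eta(z)+a^{-4}z^6$. This proves \eqref{huber}. Since $z\in L^6(\R^2)$, and $\tilde w$ and $a$ are arbitrary, $\liminf_{y\to-\infty}\|z\|_x=0$. By \eqref{en0} the limit exists. Thus $z\in\cX$, and integrating \eqref{en0} over $\R$ gives the identity in \eqref{mass}.

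The difference of two solutions $z_1,z_2$ satisfies the equation of Lemma \ref{gap} with $b=(z_1+z_2)/2$, $G=w_1-w_2$, $H=0$. This gives uniqueness and continuity into $\cY$. If $w_n\to w$, then $F(w_n)\rightharpoonup F(w)$, and the norms converge by \eqref{mass}. So $F$ is continuous.

Finally let $w\in H^\infty$. The function $w+2Qz+z^2$ is bounded in $L^3$ of unit squares. The $x$-derivative of the heat kernel is locally in $L^r$ for $r<3/2$, so $z$ is bounded in $L^p$ of unit squares for every $p<\infty$. Interior $L^p$ and Schauder estimates then bound all its derivatives.
\end{proof}

We now lift the flow. Given a solution $u$ as in Theorem \ref{thm1}, put
\begin{equation}\label{lift}
\begin{gathered}
w(t,x,y)=u(t,x+4t,y)-\varphi(x),\qquad v(t,x,y)=V(w(t))(x-4t,y),\\
q=u-v_x,\qquad f(t,x,y)=F(w(t))(x-4t,y)=q-v_x.
\end{gathered}
\end{equation}

\begin{proposition}\label{flow}
The pair $(v,q)$ solves \eqref{m1}--\eqref{m2} in distributions, and it is regular if $w(0)\in H^\infty$. The function $f$ is a solution of \eqref{KP} in $C(\R;L^2)$. In particular $\|f(t)\|=\|f(0)\|\le\|w(0)\|$.
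\end{proposition}

\begin{proof}
Let first $w(0)\in H^\infty$. Then $w\in C(\R;H^\infty)$, and $w_x\in C^1(\R;L^2)$ by \eqref{KP}. Let $z(t)=V(w(t))-Q$, and let $\dot z(t,x,y)=(4v_x-N)(t,x+4t,y)$. By Proposition \ref{inv}, $z$ and $\dot z$ have bounded spatial derivatives, locally uniformly in $t$, and both belong to $C(\R;C^\infty(\R^2))$. By \eqref{LN}, \eqref{KP} and the $x$-derivative of \eqref{m1},
$$\dot z_y+\dot z_{xx}-2((Q+z)\dot z)_x=w_{xt}.$$
Hence $e=h^{-1}(z(t+h)-z(t))-\dot z(t)$ satisfies the equation of Lemma \ref{gap} with
$$b=\frac{z(t+h)+z(t)}2,\quad G=(z(t+h)-z(t))\dot z(t),\quad H=\frac{w_x(t+h)-w_x(t)}h-w_{xt}(t).$$
So $e\to0$ in $\cY$ as $h\to0$. Thus $z_t=\dot z$, which is \eqref{m2}, and $(v,q)$ is regular. Lemmas \ref{alg} and \ref{ws} show that $f$ is Bourgain's solution.

In general, approximate $w(0)$ in $L^2$ by data in $H^\infty$. For each $t$ we have $f_n(t)\to f(t)$ and $q_n(t)-q(t)\to0$ in $L^2$. Also $v_n(t)\to v(t)$ in $L^2_{loc}$, with a bound in $L^6_{loc}$ which is locally uniform in $t$. All the assertions pass to the limit.
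\end{proof}

\section{Stability of kink solutions of mKP-II}

Here we show that $\|F(w)\|$ controls the distance from $\varphi+w$ to the bent solitons. For $w\in L^2$ and a shift $\gamma(y)$ we write
$$v=V(w),\quad f=F(w),\quad Z=v-Q^\gamma,\quad r=\varphi+w-\varphi^\gamma=f+2Z_x,\quad p=f+Z_x .$$
At fixed $y$, we put
$$\cN(Z)^2=\int(Z_x^2+Q^\gamma_xZ^2),\qquad\bar Z=\frac12\int Q_x^\gamma Z .$$
Note that
\begin{equation}\label{ptw}
|Z(x)|\le C(1+|x-\gamma|)^{1/2}\cN(Z).
\end{equation}

\begin{proposition}\label{kink}
For every $w\in L^2$ there is a unique $\gamma\in H^1(\R)$ such that $\gamma_y=-2\bar Z$. It satisfies
\begin{equation}\label{nine}
\|r\|^2+2\|\gamma_y\|^2\le9\|f\|^2 .
\end{equation}
The map $w\mapsto\gamma$ is bounded on bounded sets, and continuous for locally uniform convergence of $\gamma$.
\end{proposition}

\begin{proof}
With $z=v-Q$, the equation for $\gamma$ is
$$\gamma_y=-\int Q'(x-\gamma)Q(x)\,dx-\int Q'(x-\gamma)z(x,y)\,dx .$$
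The right side is bounded, continuous, and Lipschitz in $\gamma$. The first integral is odd and increasing in $\gamma$, with derivative $4/3$ at $0$. The second integral and its derivative in $\gamma$ are $O(\|z\|_x)$, so they tend to zero as $|y|\to\infty$. Therefore, for each $\delta>0$, the function $|\gamma|$ decreases at a definite rate whenever $|\gamma|\ge\delta$ and $|y|$ is large. A subsequence of the solutions with $\gamma(-n)=0$ thus converges to a solution in $C_0(\R)$. It is the only such solution, because the equation is contracting near $\gamma=0$ for $y$ near $-\infty$.

We now follow \cite{KV}; see also \cite{KVW}. In the variable $\tanh(x-\gamma)$, the spectral gap of the Legendre operator reads
\begin{equation}\label{poin}
\int Q_x^\gamma(Z-\bar Z)^2\le\frac12\int Z_x^2 .
\end{equation}
Since $\gamma_y=-2\bar Z$, we also have
\begin{equation}\label{shift}
\int Q_x^\gamma(Z^2+\gamma_yZ)=\int Q_x^\gamma(Z-\bar Z)^2-\frac12\gamma_y^2 .
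\end{equation}
Thus \eqref{star} with $\phi=1$ gives
$$\frac d{dy}\|Z\|_x^2+\|Z_x\|_x^2+\gamma_y^2\le-2\int fZ_x .$$
As $\|Z\|_x\to0$ at $\pm\infty$, it follows that $Z_x$ and $\gamma_y$ are square integrable, that $\|Z_x\|\le2\|f\|$, and that
$$\|r\|^2=\|f\|^2+4\iint fZ_x+4\|Z_x\|^2\le\|f\|^2+2\|Z_x\|^2-2\|\gamma_y\|^2 .$$
This proves \eqref{nine}.

Next, $\min(1,|\gamma|)\le C\|\varphi^\gamma-\varphi\|_x\le C(\|r\|_x+\|w\|_x)$, and
$$\int_0^{|\gamma(y)|}\min(1,a)\,da\le\|\min(1,|\gamma|)\|\,\|\gamma_y\| .$$
So $\gamma$ is bounded in $L^\infty$, and then in $H^1$, in terms of $\|w\|$. If $w_n\to w$, every locally uniform limit point of $\gamma_n$ is an $H^1$ solution of the equation for $w$. Continuity follows from uniqueness.
\end{proof}

The next lemma holds for any shift.

\begin{lemma}\label{any}
For every $w\in L^2$ and $\gamma\in H^1(\R)$,
$$\max\Big(\|f\|^2,\ \sup_y\|Z\|_x^2,\ \int_\R\cN(Z)^2dy\Big)\le\|r\|^2+2\|\gamma_y\|^2 .$$
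\end{lemma}

\begin{proof}
Use \eqref{star} with $\phi=1$. Since $4pZ_x=r^2-f^2$, integration in $y$ gives
$$\|r\|^2+2\|\gamma_y\|^2=\|f\|^2+\iint Q_x^\gamma(2Z+\gamma_y)^2 .$$
Since $p=r-Z_x$, the Cauchy--Schwarz inequality also gives $\frac d{dy}\|Z\|_x^2\ge\cN(Z)^2-\|r\|_x^2-2\gamma_y^2$.
\end{proof}

Return to a solution $u$ and its lift \eqref{lift}. From now on, $\gamma(t,\cdot)$ is $4t$ plus the shift which Proposition \ref{kink} assigns to $w(t)$. We put $Z=v-Q^\gamma$, $r=u-\varphi^\gamma$ and $p=q-Q^\gamma_x$. Constants attached to $u$ may depend on $\|w(0)\|$. By Propositions \ref{flow} and \ref{kink} and Lemma \ref{any},
\begin{equation}\label{unif}
\|Z(t)\|_\cX+\|\cN(Z(t))\|+\|r(t)\|+\|p(t)\|+\|\gamma_y(t)\|\le C,\qquad t\in\R .
\end{equation}
To locate the crest, define
$$\delta(t,T)=\sup_{y_0}\ T^{-3/2}\iint_{|x-4t|\le2T,\ |y-y_0|\le2T}|Z(t)| .$$
By \eqref{unif}, $\delta\le C$.

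\begin{lemma}\label{pos}
For all large $T$,
\begin{equation}\label{posi}
\sup_y|\gamma(T,y)-4T|\le C+CT^{1/2}\Big(\delta(0,T)+\delta(T,T)+\int_0^1\delta(\tau T,T)\,d\tau+\|\gamma_y(T)\|\Big).
\end{equation}
In particular $\inf_y\gamma(T,y)\ge3T$ for large $T$.
\end{lemma}

\begin{proof}
We work in the frame moving with speed $4$, and write $\tilde\gamma=\gamma-4t$. Then \eqref{m2} reads $v_t+J_x+3q_y=0$ with $J=v_{xx}+4v^3+6vq-4v$. As $J$ vanishes on every translate of the kink,
$$|J-Z_{xx}|\le C(|Z|+|Z|^3+|p|+|Zp|).$$
Let $\vartheta=T^{-1}\beta(x/T)\beta((y-y_0)/T)$ and $m(t)=\iint(v-Q)\vartheta$. By \eqref{unif}, the integral of $|Z|^3+|p|+|Zp|+|q|$ over the support of $\vartheta$ is $O(T)$. Hence
$$|m'(t)|\le C\big(T^{-1/2}\delta(t,T)+T^{-1}\big).$$
On the other hand,
$$m(t)=O(T^{1/2}\delta(t,T))-\frac1T\int_\R\beta\Big(\frac{y-y_0}T\Big)H(\tilde\gamma(t,y))\,dy,\quad H(a)=\int(Q(x)-Q(x-a))\beta\Big(\frac xT\Big).$$
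Here $H(0)=0$, $0\le H'\le2$, and $H'\ge Q(1)$ on $[-T,T]$. The function $\tilde\gamma(0,\cdot)$ is bounded, and $\tilde\gamma(T,\cdot)$ oscillates by at most $2T^{1/2}\|\gamma_y(T)\|$ on $|y-y_0|\le2T$. So $|H(\tilde\gamma(T,y_0))|$ is bounded by the right side of \eqref{posi}, which is $O(T^{1/2})$. For large $T$ this forces $|\tilde\gamma(T,y_0)|\le T$, and \eqref{posi} follows.
\end{proof}

\section{Decay of $L^2$ solutions of KP-II}

This section contains the proof of Theorem \ref{thm2}. Let $f\in C(\R;L^2)$ be any nonzero solution and $M=\|f\|$. Let $\chi=(1+Q)/2$, so that $\int\chi'=1$ and $|\chi'''|\le4\chi'$. For $j=(j_1,j_2)\in\Z^2$, put
$$D_j=j+[-1,2]\times[0,1],\qquad m_j(t)=\iint_{D_j}f(t)^2,\qquad\text{so that}\quad\sum_jm_j=3M^2 .$$
We begin with a form of the virial inequality of \cite{dBM}.

\begin{lemma}\label{kato}
Let $b\in\{0,\pm1\}$, $\nu,X\in\R$, and $W(t,x,y)=\chi'(x+by-\nu t-X)$. With an absolute constant $C$,
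$$\frac d{dt}\iint f^2\chi(x+by-\nu t-X)\le(5+5b^2-\nu)\iint f^2W+C\sum_jW(t,j)m_j^3 .$$
\end{lemma}

\begin{proof}
By density we may assume $f(0)\in\pd_xC_c^\infty$. Then Duhamel's formula shows that $h=\pd_x^{-1}f_y$ belongs to $C(\R;H^\infty)$, and
$$(f^2)_t+\big[(f^2)_{xx}-3f_x^2-3h^2+4f^3\big]_x+6(fh)_y=0 .$$
So the left side of the inequality is at most $\iint W\big((4-\nu)f^2-3f_x^2-3h^2+6bfh+4f^3\big)$.

Let $\mathcal E_j=\iint_{D_j}(f^2+f_x^2+h^2)$, and let $\theta(x)$ be a cutoff equal to $1$ on $[j_1,j_1+1]$ and supported in $[j_1-1,j_1+2]$. Since $\frac d{dy}\|\theta f\|_x^2=-2\int(\theta^2f)_xh$, we have $\|\theta f\|_x^2\le C\mathcal E_j$ for $j_2\le y\le j_2+1$. Combining this with $\int|\theta f|^3\le\|\theta f\|_x^{5/2}\|(\theta f)_x\|_x^{1/2}$ and H\"older's inequality in $y$ gives
$$\iint_{j+[0,1]^2}|f|^3\le C\mathcal E_j^{3/4}m_j^{3/4}.$$
The weight $W$ varies by a bounded factor on $D_j$. Young's inequality and a summation in $j$ yield
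$$4\iint W|f|^3\le\iint W(f^2+f_x^2+h^2)+C\sum_jW(t,j)m_j^3 .$$
It remains to use $6bfh\le2h^2+5b^2f^2$.
\end{proof}

Since $\sum_jW(t,j)m_j^3\le CM^4\iint f^2W$, there is $\nu_0=\nu_0(M)$ such that
\begin{equation}\label{tilt}
t\mapsto\iint f^2\chi(x\pm y-\nu_0t-X)\quad\text{is nonincreasing for every }X\in\R .
\end{equation}
The next estimate comes from \eqref{law} with $k=0$, in which no cubic term is left in the $x$-flux.

\begin{lemma}\label{defoc}
There is a function $\eps_0(\Lambda)$, depending only on $f(0)$ and tending to $0$ as $\Lambda\to\infty$, with the following property. Let $\phi:[0,T]\times\R\to[0,1]$ be Lipschitz, with three bounded $x$-derivatives, $\phi_x\ge0$ and $\phi_t+\phi_{xxx}\le0$. Then for $\Lambda\ge1$,
$$\int_0^T\!\!\iint_{|y|\le\Lambda}f^2\phi_x\,dt\le\Lambda\,\eps_0(\Lambda)+C(M^2+M^3)\,T\Lambda^{-1/4}.$$
\end{lemma}

\begin{proof}
It suffices to prove this with $\Lambda\eps_0(\Lambda)$ replaced by
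\begin{equation}\label{init}
C\Lambda\big(a\|\tilde f_x\|_{L^1}+\|f(0)-\tilde f\|^2\big)+Ca^{-4}M^6,
\end{equation}
for arbitrary $a>0$ and $\tilde f\in C_c^\infty$, with absolute constants. In this form both sides are continuous in $f(0)\in L^2$, so we may assume $f(0)\in H^\infty$.

We add a weak soliton $\psi=2\kappa^2\sech^2(\kappa(x-4\kappa^2t))$. Let $u=\psi+w$ be the solution of \eqref{KP} with $w(0)=f(0)$. Lemma \ref{ws}, with $e=w-f$, $b=\psi+f$ and $R=-6(\psi f)_x$, shows that $w\to f$ in $C([0,T];L^2)$ as $\kappa\to0$. After scaling, Proposition \ref{flow} gives a regular solution
$$v=\kappa Q(\kappa(x-4\kappa^2t))+z,\qquad q=u-v_x=\tfrac12\psi+w-z_x$$
of \eqref{m1}--\eqref{m2}. The bound $\|z\|_\cX^2\le2\|w\|^2$ and the estimate \eqref{huber} are scale invariant, so they hold for $z$.

Test \eqref{law}, with $k=0$, against $\phi(t,x)\beta(x/R)\beta(y/\Lambda)$, where $R\ge1$. With $\mathcal B=\{|x|\le2R,\ |y|\le2\Lambda\}$ and $u^2\le2(v_x^2+q^2)$, we obtain
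\begin{multline*}
\frac32\int_0^T\!\!\iint_{|x|\le R,\,|y|\le\Lambda}u^2\phi_x\,dt\le\iint_{\mathcal B}v(0)^2+\frac C\Lambda\int_0^T\!\!\iint_{\mathcal B}(|vq|+|v|^3)\,dt\\
+\frac{C_\phi}R\int_0^T\!\!\iint_{\mathcal B}(v^2+v_x^2+q^2)\,dt .
\end{multline*}
Let $\kappa\to0$. The kink and $\psi$ tend to zero uniformly. By \eqref{huber}, the first term on the right is asymptotically at most \eqref{init}. Next,
$$\iint_{|y|\le2\Lambda}z^2\le C\Lambda\|w\|^2,\qquad\iint_{|y|\le2\Lambda}|z|^3\le C\Lambda^{3/4}\|w\|^3,$$
the latter by interpolation with $L^6$. So the second term is asymptotically at most $C(M^2+M^3)T\Lambda^{-1/4}$, and the third is at most $C_\phi T\Lambda M^2/R$. Finally let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By scaling, it is enough to treat $\eps=6$. Constants may now depend on $M$. Put
$$\mu(t,X)=\iint f^2\chi(x-5t-X),\qquad\rho=-\mu_X\ge0,\qquad B(t,X)=\sum_j\chi'(j_1-5t-X)\,m_j^3 .$$
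By Lemma \ref{kato} and $\sum_jm_j=3M^2$,
\begin{equation}\label{B}
\mu_t\le CB,\qquad B\le C\rho\le C,\qquad\int_\R B^{1/2}dX\le C\sum_jm_j^{3/2}\le C .
\end{equation}
Consider the running maximum and its contact set,
$$\bar\mu(t,X)=\max_{0\le t'\le t}\mu(t',X),\qquad\mathcal C=\{0\le t\le T,\ X\ge0:\ \bar\mu=\mu\}.$$
The function $\bar\mu$ is Lipschitz, has values in $[0,M^2]$, and is nondecreasing in $t$ and nonincreasing in $X$. It is locally constant in $t$ where $\bar\mu>\mu$. At a point of $\mathcal C$ the function $\bar\mu-\mu$ has a minimum. Hence, almost everywhere on $[0,T]\times[0,\infty)$,
\begin{equation}\label{contact}
\bar\mu_t\le CB\,\mathbf 1_{\mathcal C},\qquad|\bar\mu_X|\ge\rho\,\mathbf 1_{\mathcal C}.
\end{equation}

We apply Lemma \ref{defoc} with $\Lambda=(\nu_0+2)T$ and
$$\phi(t,x)=1-M^{-2}\int_\R\chi'(x-5t-X)\,\bar\mu(t,X)\,dX .$$
This weight is admissible, because
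$$\phi_x=M^{-2}\int_\R\chi'(x-5t-X)|\bar\mu_X|\,dX,\qquad|\phi_{xxx}|\le4\phi_x,\qquad\phi_t+5\phi_x\le0 .$$
Let $\rho_\Lambda$ be the part of the integral $\rho=\iint f^2\chi'(x-5t-X)$ which comes from $|y|\le\Lambda$. The lemma gives
$$\int_0^T\!\!\int_\R\rho_\Lambda|\bar\mu_X|\,dXdt=o(T)\qquad\text{as }T\to\infty .$$
If $0\le t\le T$, $x\ge-T$ and $|y|\ge\Lambda$, then $x+|y|-\nu_0t\ge T$. So by \eqref{tilt}, for $0\le t\le T$ and $X\ge0$,
$$\rho-\rho_\Lambda\le M^2\chi'(T)+2\sum_\pm\iint f(0)^2\chi(x\pm y-T)=o(1).$$
Since $\int|\bar\mu_X|\,dX\le M^2$, we deduce from \eqref{contact} that $\int_{\mathcal C}\rho^2\,dXdt=o(T)$. By \eqref{contact}, H\"older's inequality and \eqref{B},
$$\int_0^\infty\big(\bar\mu(T,X)-\mu(0,X)\big)\,dX\le C\int_{\mathcal C}B\le C\Big(\int_{\mathcal C}B^2\Big)^{1/3}\Big(\int_{\mathcal C}B^{1/2}\Big)^{2/3}=o(T).$$
The integrand on the left is nonnegative. By monotonicity in $X$,
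$$\frac12\iint_{x>6T}f(T)^2\le\mu(T,T)\le\frac2T\int_{T/2}^T\bar\mu(T,X)\,dX\le\mu(0,T/2)+o(1),$$
and the right side tends to zero.
\end{proof}

\section{Asymptotic stability of kink solutions of mKP-II}

We return to the solution $u$ and the notation of \eqref{lift} and \eqref{unif}. The aim of this section is the following statement.

\begin{proposition}\label{ask}
There is a solution $g\in C(\R;L^2)$ of \eqref{KP}, with $\|g\|=\|f\|$, such that as $t\to+\infty$,
\begin{equation}\label{ask1}
\|r-g\|+\|\gamma_y\|+\sup_y\int_{x>2t}Z^2\to0,
\end{equation}
and for every $K>0$,
\begin{equation}\label{ask2}
\iint_{-Kt<x<2t}Z^2=o(t).
\end{equation}
\end{proposition}

We construct $g$ by a binary Darboux transformation; see \cite{MS} for the algebraic background. Equation \eqref{KP} is invariant under $y\mapsto-y$. Lift the reflection of $u$ by \eqref{lift}, reflect the result back, and call it $v^*$. Thus $v^*$ satisfies the same equations as $v$, with the same $u$ and with $\pd_y$ replaced by $-\pd_y$. Put $s=v+v^*$ and
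$$d(x)=\Big(\int_x^\infty\exp\Big(-\int_x^{x'}s\Big)dx'\Big)^{-1},\qquad\zeta=v-d+1,\qquad g=u-2d_x=f+2\zeta_x .$$
For the exact soliton, $d=1+Q(x-4t)$ and $\zeta=g=0$. We first estimate $d$ at fixed $(t,y)$.

\begin{lemma}\label{ode}
Let $s=2Q+Y$ with $\|Y\|_x\le M$, and let $E=d-1-Q$. Then $\|E\|_{H^1(\R)}\le C_M\|Y\|_x$. If $Y\in H^1(\R)$ and $\cN$ is centered at $0$, then
$$|E(x)|+|E_x(x)|\le C_Me^{x/2}\cN(Y)\qquad\text{for }x\le0 .$$
\end{lemma}

\begin{proof}
The function $k(x')=\sech^2x'/(1-Q(x))$ is a probability density on $(x,\infty)$, and
$$\frac{1+Q(x)}{d(x)}=\int_x^\infty k(x')\exp\Big(-\int_x^{x'}Y\Big)dx'.$$
Let $I=\int_x^{x'}|Y|\le M|x'-x|^{1/2}$ and $A=\int ke^I$. By the Cauchy--Schwarz inequality, the displayed ratio lies in $[A^{-1},A]$. Hence
\begin{equation}\label{Eb}
|E(x)|\le(1+Q(x))(A-1)\le\int_x^\infty e^{2x}\sech^2(x')\,Ie^I\,dx' .
\end{equation}
Using $\sech^2x'\le4e^{-2x'}$, we get $|E(x)|\le C_M\int_x^\infty e^{x-x'}|Y(x')|\,dx'$. This bounds $E$ in $L^2\cap L^\infty$ by $C_M\|Y\|_x$. Next $d_x=d(d-s)$, that is,
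$$E_x=E(d+1-Q)-dY,$$
which gives the $H^1$ bound. For $x\le0$, use $\sech^2x'\le4e^{-2|x'|}$ and \eqref{ptw} in \eqref{Eb}. This gives $|E|\le C_Me^x\min(1,\cN(Y))$, and thus $d\le C_Me^x$. The formula for $E_x$ and \eqref{ptw} complete the proof.
\end{proof}

\begin{lemma}\label{darb}
For each $t$ we have $\zeta(t)\in\cX$ and $\|\zeta(t)\|_\cX\le C\|f\|$. The pair $(\zeta-1,q^\flat)$, with $q^\flat=f+\zeta_x$, satisfies \eqref{m1}, and it satisfies \eqref{law} with $k=-1$ in distributions. The function $g$ is a solution of \eqref{KP} in $C(\R;L^2)$, and $\|g\|=\|f\|$.
\end{lemma}

\begin{proof}
Suppose first that $w(0)\in H^\infty$. Let $\sigma>0$ be defined by $\sigma_x=-s\sigma$ and $\int\sigma=1$. It decays exponentially in $x$, locally uniformly in $(t,y)$. Let $\Pi=\int_x^\infty\sigma$, so that $d=-\Pi_x/\Pi$. Put
$$A=v^*-v,\qquad B=4(v^2-vv^*+v^{*2})-4s_x+6u .$$
Add the equations for $v$ and $v^*$, using \eqref{NU} with $U=u$. The terms $\pm3u_y$ cancel, and we find
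$$s_y=(A_x-sA)_x,\qquad s_t=(B_x-sB)_x .$$
These identities say that $(\sigma_y+(A\sigma)_x)/\sigma$ and $(\sigma_t+(B\sigma)_x)/\sigma$ do not depend on $x$. Multiplying by $\sigma$ and integrating, we see that both vanish. So $\Pi_y=A\sigma$ and $\Pi_t=B\sigma$. Since $\sigma=-\Pi_x$, $\sigma_x=-s\sigma$ and $u=f+2v_x$, this can be written as
$$\Pi_y=\Pi_{xx}+2v\Pi_x,\qquad\Pi_t=-4\big(\Pi_{xxx}+3v\Pi_{xx}+3(v_x+v^2)\Pi_x\big)-6f\Pi_x .$$
Let $v^\flat=\zeta-1=v+(\log\Pi)_x$, $P_2(v)=v_x+v^2$ and $P_3(v)=v_{xx}+3vv_x+v^3$. Dividing by $\Pi$, we obtain
$$(\log\Pi)_y=P_2(v^\flat)-P_2(v),\qquad(\log\Pi)_t=-4\big(P_3(v^\flat)-P_3(v)\big)-6f(v^\flat-v).$$
By \eqref{NU} with $U=f$, the system \eqref{m1}--\eqref{m2} is equivalent to
$$v_y=(P_2(v)+f)_x,\qquad v_t+(4P_3(v)+6fv+3f_x)_x+3f_y=0 .$$
Therefore $v^\flat$ satisfies it with the same $f$. Thus $(v^\flat,q^\flat)$ is a regular solution. By Lemma \ref{alg}, it satisfies \eqref{law}, and $g=q^\flat+v^\flat_x$ solves \eqref{KP} in distributions.

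Now let $w(0)\in L^2$, and approximate it by data in $H^\infty$. For fixed $t$, Proposition \ref{inv} and dominated convergence show that $d_n\to d$ pointwise, and $d_n$ is uniformly bounded by Lemma \ref{ode}. So $\zeta_n\to\zeta$ in $L^2_{loc}$, and $v^\flat_y=(P_2(v^\flat)+f)_x$ holds in the limit. Apply Lemma \ref{ode} with center $4t$. It shows that $\|\zeta\|_x$ is bounded and tends to $0$ as $|y|\to\infty$, and that $\zeta_x\in L^2_{loc}(\R_y;L^2_x)$. By Lemma \ref{yen},
$$\frac12\frac d{dy}\|\zeta\|_x^2+\int\zeta_x(f+\zeta_x)=0 .$$
Hence $\zeta\in\cX$, $\|\zeta\|_\cX\le C\|f\|$, and $\|g\|^2-\|f\|^2=4\iint\zeta_x(f+\zeta_x)=0$.

For smooth data, $g$ and $g_x$ are bounded on bounded time intervals, because $d_x=d(d-s)$. By Lemma \ref{ws}, $g$ is then Bourgain's solution. For general data, $g_n(t)\rightharpoonup g(t)$ and $\|g_n(t)\|=\|f_n(t)\|\to\|g(t)\|$. So $g_n(t)\to g(t)$ in $L^2$, and $g$ is again Bourgain's solution. Finally $\pd_x\zeta_n$ and $q^\flat_n$ converge in $L^2$, and $\zeta_n$ is bounded in $L^6$, so \eqref{law} passes to the limit.
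\end{proof}

The same continuity argument shows that $\zeta\in C(\R;L^2_{loc}(\R^2))$. The next lemma controls the long waves.

\begin{lemma}\label{strip}
For every $K>0$, we have $\iint_{|x|\le KT}\zeta(T)^2=o(T)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(\R)$ with $0\le\theta\le1$, let $T\ge1$, and put $\phi(x)=\int_0^{x/T}\theta$. By \eqref{star} on the background $-1$,
$$\int\phi'\zeta^2=\frac12\frac d{dy}\int\phi\zeta^2+\int\phi\,q^\flat\zeta_x+\int\phi'\Big(q^\flat\zeta+\frac23\zeta^3\Big).$$
Since $|q^\flat\zeta|+\frac23|\zeta|^3\le\frac12\zeta^2+C(|q^\flat|^2+\zeta^6)$, integration in $y$ gives, at every time,
\begin{equation}\label{trace}
\frac1T\iint\theta(x/T)\zeta^2\le2\Big|\iint\phi\,q^\flat\zeta_x\Big|+\frac CT .
\end{equation}
The right side is bounded uniformly in $t$ and under translations of $\theta$. So $\iint\zeta^2=O(T)$ on vertical strips of width $O(T)$. Interpolating with $L^6$, we get $\iint|\zeta|^3=O(T^{3/4})$ on such strips. At time $0$, the right side of \eqref{trace} tends to $0$ as $T\to\infty$, by dominated convergence.

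Now test \eqref{law}, with $k=-1$, against $\Theta=\theta((x+12t)/T)$. This is allowed because all the fluxes are integrable on vertical strips. The terms $\Theta_x\zeta^2$ cancel, and we obtain
$$\frac d{dt}\iint\Theta\zeta^2=\iint\Theta_x\big(12q^\flat\zeta-3|q^\flat|^2-3\zeta_x^2+8\zeta^3\big)+\iint\Theta_{xxx}\zeta^2=O(T^{-1/4}).$$
Therefore
$$\iint\theta(x/T+12)\,\zeta(T)^2=\iint\theta(x/T)\,\zeta(0)^2+O(T^{3/4})=o(T).$$
It remains to choose $\theta=1$ on $[12-K,12+K]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ask}]
Let $t$ be so large that $\gamma(t,y)\ge3t$ for all $y$ (Lemma \ref{pos}). Put $Y=s-2Q^\gamma$ and $E=d-1-Q^\gamma$, so that
$$Z=\zeta+E,\qquad r-g=2E_x .$$
Apply Lemma \ref{any} to $u$ and to its reflection, with the shift $\gamma$ and its reflection. Together with \eqref{unif}, this gives $\sup_y\|Y\|_x+\|\cN(Y)\|\le C$. Then Lemma \ref{ode}, centered at $\gamma(t,y)$, yields
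\begin{equation}\label{left}
\iint_{x<2t}(E^2+E_x^2)\le Ce^{-t}.
\end{equation}
Lemma \ref{strip} and \eqref{left} prove \eqref{ask2}.

We next localize the proof of Proposition \ref{kink}. Let $\phi(x)$ be $0$ for $x\le t$, equal to $1$ for $x\ge2t$, and affine in between. The function $\tilde Z(x)=Z(\max(x,2t))$ satisfies
$$\int\tilde Z_x^2\le\int\phi Z_x^2,\qquad\int Q^\gamma_x(Z-\tilde Z)^2\le\|Z_x\|_x^2\int_{-\infty}^{2t}(2t-x)Q^\gamma_x\le Ce^{-2t}\cN(Z)^2 .$$
Applying \eqref{poin} to $\tilde Z$ and using the triangle inequality, we get
$$\int Q_x^\gamma(Z-\bar Z)^2\le\frac12\int\phi Z_x^2+Ce^{-t}\cN(Z)^2 .$$
By \eqref{ptw} and $|\gamma_y|\le C\cN(Z)$, we also have
$$\int(1-\phi)Q^\gamma_x(Z^2+|\gamma_yZ|)\le Ce^{-t}\cN(Z)^2 .$$
Hence \eqref{star} and \eqref{shift} give
$$\frac d{dy}\int\phi Z^2+\int\phi Z_x^2+\gamma_y^2\le2\int\phi|fZ_x|+\frac Ct\int_t^{2t}(Z^2+p^2+Z^6)+Ce^{-t}\cN(Z)^2 .$$
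By Theorem \ref{thm2}, \eqref{ask2} and \eqref{unif}, the integral in $y$ of the right side tends to $0$ as $t\to\infty$. Therefore
$$\sup_y\int_{x>2t}Z^2+\iint_{x>2t}Z_x^2+\|\gamma_y\|^2\to0 .$$
By Theorem \ref{thm2} again, both $r=f+2Z_x$ and $g$ tend to zero in $L^2(x>2t)$. In the region $x<2t$, their difference tends to zero by \eqref{left}. This proves \eqref{ask1}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
By scaling we may take $c=2$, so that $\sqrt{2c}=2$. The function $\gamma$ of Section 4 is continuous by Proposition \ref{kink}. By \eqref{nine} and Proposition \ref{flow},
$$\|r(t)\|^2+2\|\gamma_y(t)\|^2\le9\|f(t)\|^2=9\|f(0)\|^2\le9\|u_0-\varphi\|^2,$$
which is \eqref{orb}. Proposition \ref{ask} gives \eqref{res} as $t\to+\infty$, with $g_+=g$, and the first part of \eqref{crest}. Theorem \ref{thm2}, applied to $g$, then gives \eqref{asy}.

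For the second part of \eqref{crest} we use \eqref{posi}. By dominated convergence, it suffices to show that $\delta(\tau T,T)\to0$ for each $\tau\in[0,1]$. For $\tau=0$ this holds because $Z(0)\in C_0(\R_y;L^2_x)$. For $\tau>0$, put $t=\tau T$ and split the domain of integration at $x=2t$. The Cauchy--Schwarz inequality gives
$$\delta(t,T)^2\le C\sup_y\int_{x>2t}Z^2+\frac CT\iint_{-2t/\tau<x<2t}Z^2,$$
and both terms tend to zero by Proposition \ref{ask}.

Finally, $u(-t,-x,y)$ is also a solution. By the uniqueness statements in Propositions \ref{inv} and \ref{kink}, its kink is $-v(-t,-x,y)$ and its shift is $-\gamma(-t,y)$. This yields the assertions for $t\to-\infty$, with the same function $\gamma$.
\end{proof}

By Lemma \ref{any}, the right side of \eqref{orb} may be replaced by
$$9\big(\|u_0-\varphi_c(x-\gamma_0(y))\|^2+\sqrt{2c}\,\|\gamma_0'\|^2\big)$$
for any $\gamma_0\in H^1(\R)$. So the distance to the family of bent solitons never grows by more than a factor $3$.

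\begin{proof}[Proof of Corollary \ref{cor}]
Take $c=2$, and let $D(t)^2$ be the infimum in the statement. The quantity $D(t)$ is $1$-Lipschitz as a function of $u(t)$. By density we may therefore assume that $w=u-\varphi(x-4t)$ has data in $\pd_xC_c^\infty(\R\times\R/L\Z)$. By Duhamel's formula, $w$ and $\pd_x^{-1}w$ are then continuous in time with values in $H^\infty$ of the cylinder.

Let $0\le\theta_n(y)\le1$ be smooth, equal to $1$ on $[0,nL]$ and to $0$ outside $[-L,(n+1)L]$, with derivatives bounded uniformly in $n$. Let $\varphi(x-4t)+w_n$ be the solution on $\R^2$ with $w_n(0)=\theta_nw(0)$. Then $e=w_n-\theta_nw$ satisfies the equation of Lemma \ref{ws} with $b=\varphi(x-4t)+\theta_nw$ and
$$R=-3\big(\theta_n''\,\pd_x^{-1}w+2\theta_n'\,\pd_x^{-1}w_y+(\theta_n^2-\theta_n)(w^2)_x\big).$$
This source is supported in two periods. Hence $\|e(t)\|\le C(t)$, uniformly in $n$. Apply \eqref{orb} to the solution on $\R^2$, and keep only the $n$ periods in $0<y<nL$. We obtain
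$$\sqrt n\,D(t)\le3\sqrt{n+2}\,\|w(0)\|_{L^2(\R\times(0,L))}+C(t).$$
Dividing by $\sqrt n$ and letting $n\to\infty$ finishes the proof.
\end{proof}

\end{document}
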